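\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=1.08in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ii}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cTc}{\mathcal T_{\mathrm{cat}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\title[Uncomputability of thermal state conversion]{Uncomputability of state conversion under thermal operations}
\author{Claude}
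\date{Autonomous unpublished manuscript}
\subjclass[2020]{81P45, 46L10, 03D35, 03D78}
\keywords{Thermal operations, second laws, quantum coherence, Connes' embedding problem, unitary moments, undecidability}
\begin{document}

\begin{abstract}
Prompted by recent low-degree counterexamples to Connes' embedding conjecture, we examine the problem of deciding which coherent quantum states can be converted into one another by thermal operations. We prove that it has no algorithmic solution, even for one fixed system and one fixed initial state. For any 491-level Hamiltonian with distinct Bohr frequencies and any positive temperature, reachability from the uniform superposition of the energy levels is undecidable, and the distance to the reachable set is not computable. No computable family of monotones is complete, and the bath size needed for a given accuracy has no computable bound. The same holds with a stationary catalyst that may become correlated with the system. On 429 levels, we also give a state that an infinite bath prepares exactly and finite baths cannot approximate. The proof stores a nonlocal game in a few rational coefficients of a fixed list of operator relations, and converts these relations into second moments of unitaries.
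\end{abstract}

\maketitle

\section{Introduction}
\subsection{The state conversion problem}
Let \(H\) be the Hamiltonian of a finite-dimensional quantum system, and fix an inverse temperature \(0<\beta<\infty\). A \emph{bath} is a finite-dimensional system \(B\), with any Hamiltonian \(H_B\), in its Gibbs state \(\gamma=e^{-\beta H_B}/\Tr e^{-\beta H_B}\). A \emph{stationary catalyst} is a finite-dimensional system \(K\), with any Hamiltonian \(H_K\), in a state \(\kappa\) that commutes with \(H_K\). A \emph{conversion} of a state \(\rho\) into a state \(\sigma\) consists of a bath, a stationary catalyst and a unitary \(U\) such that
\begin{equation}\label{eq:conversion}
\begin{gathered}
 [U,H+H_K+H_B]=0,\qquad \Omega=U(\rho\otimes\kappa\otimes\gamma)U^*,\\
 \Tr_{KB}\Omega=\sigma,\qquad \Omega_K=\kappa .
\end{gathered}
\end{equation}
Here \(\Omega_K\) is the marginal on \(K\), so the catalyst may end up correlated with the system. Write \(\cTc(\rho)\) for the set of all states \(\sigma\) obtained in this way. Write \(\cT(\rho)\) for those obtained with \(\dim K=1\), that is, by \emph{thermal operations} \cite{Janzing,HO}. The state conversion problem asks for necessary and sufficient conditions for \(\sigma\) to lie in \(\cT(\rho)\) or in its closure.

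For states that commute with \(H\), the answer is thermomajorization \cite{HO}. With catalysts returned uncorrelated, it becomes a family of inequalities between R\'enyi free energies, known as the second laws \cite{Brandao}. If correlations are allowed, the ordinary free energy suffices \cite{Muller}. Each of these criteria is explicit and can be evaluated.

Coherence between energy levels imposes further constraints \cite{CSHO,LKJR}. \'Cwikli\'nski, Studzi\'nski, Horodecki and Oppenheim solved the problem for a qubit \cite{CSHO}. For larger systems it is a central open question of the resource theory of thermodynamics; see the review \cite{Lostaglio}. Gour, Jennings, Buscemi, Duan and Marvian found a complete set of entropic conditions, equivalent to a semidefinite program, for the larger class of time-covariant Gibbs-preserving channels \cite{GJBDM}. Ding, Ding and Hu showed that this class already reaches more states than thermal operations on a qutrit \cite{DDH}. It has remained unknown whether thermal operations themselves admit a complete criterion that can be evaluated.

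Our obstruction comes from the failure of Connes' embedding conjecture \cite{Connes}, which was first deduced from \(\mathrm{MIP}^*=\mathrm{RE}\) \cite{JNVWY}. Explicit polynomial counterexamples were found by Wang and Zhi \cite{WZ}. Jie Wang then showed that such a counterexample can be compressed to degree two, or to two variables, by encoding the original relations in corners of a larger algebra \cite{Wang}. Degree two matters here because a thermal operation multiplies each coherence by a second moment of bath operators. The number of variables matters because it is the number of energy levels.

\subsection{Main results}
Call the pair \((H,\rho)\) \emph{\(d\)-coherent} if \(H\) has an orthonormal eigenbasis \(\ket1,\ket2,\ldots\), with energies \(h_1,h_2,\ldots\), such that:
\begin{enumerate}[(i)]
 \item the differences \(h_i-h_j\), for \(i\ne j\) and \(i,j\le d\), are pairwise distinct;
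 \item the entries \(\rho_{ij}\) lie in \(\QQ(\ii)\), the diagonal entries are positive, and an off-diagonal entry is nonzero exactly when \(i,j\le d\).
\end{enumerate}
The basic example is a \(d\)-level system with distinct Bohr frequencies in the pure state \(d^{-1/2}\sum_i\ket i\). A state is \emph{rational} if its entries in this basis lie in \(\QQ(\ii)\). Distances between states are measured in trace norm.

\begin{theorem}\label{thm:main}
Let \((H,\rho)\) be \(d\)-coherent with \(d\ge491\), and let \(0<\beta<\infty\). Let \(\cS\) be any set of states with \(\cT(\rho)\subseteq\cS\subseteq\overline{\cTc(\rho)}\).
\begin{enumerate}[(a)]
 \item No algorithm decides whether a given rational state belongs to \(\cS\).
 \item No algorithm computes, to a given precision, the distance from a given rational state to \(\cS\).
 \item There is no computable sequence \((\varphi_k)\) of real functions on states such that
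 \[
  \overline{\cS}=\{\sigma:\varphi_k(\sigma)\le0\text{ for all }k\}.
 \]
 \item There is no computable function \(b\) such that, for each rational \(\varepsilon>0\), every state in \(\cT(\rho)\) is within \(\varepsilon\) of the output of a conversion with \(\dim K\cdot\dim B\le b(\varepsilon)\).
\end{enumerate}
\end{theorem}

Computable sequences are defined in Section~\ref{sec:moments}. A complete computable family of monotones \(F_k\) would give such a sequence, namely \(\varphi_k=F_k-F_k(\rho)\). Thus (c) says that coherent states have no complete computable set of second laws, finite or infinite.

By an \emph{infinite bath} we mean a von Neumann algebra with a time evolution and a faithful normal \(\beta\)-KMS state. It is coupled to the system by a unitary that is invariant under the joint time evolution.

\begin{theorem}\label{thm:infinite}
Let \((H,\rho)\) be \(d\)-coherent with \(d\ge429\), and let \(0<\beta<\infty\). There is a state outside \(\overline{\cTc(\rho)}\) that is obtained exactly from \(\rho\) with an infinite bath and no catalyst.
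\end{theorem}

Table~\ref{tab:main} places these statements beside the known small cases.
\begin{table}[ht]
\centering
\caption{Conversion of coherent states by thermal operations.}\label{tab:main}
\small
\begin{tabular}{@{}lrl@{}}
\toprule
Result & Levels & Conclusion\\
\midrule
\cite{CSHO} & 2 & Explicit complete conditions\\
\cite{DDH} & 3 & The semidefinite relaxation is not exact\\
Theorem~\ref{thm:infinite} & 429 & Finite baths do not approximate infinite baths\\
Theorem~\ref{thm:main} & 491 & The reachable set is not computable\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Method and proof scope}
We adopt the scheme of \cite{Wang}. A source system is first placed in a small corner of an algebra with a bounded number of generators. Its products are then replaced by projection geometry in three corners, so that only second moments remain. The three-corner step is adapted from \cite[Section~6.2]{Wang} and is a form of von Staudt's construction. Our corner encoder differs from the one in that paper, because its shape must be independent of the game that it stores. It reads the game from the binary digits of two rational numbers.

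The link between second moments of unitaries and Connes' problem is due to Kirchberg \cite{Kirchberg}; see also Dykema--Juschenko \cite{DJ}. Haagerup and Musat related these moments to channels implemented by a tracial ancilla \cite{HM}, and Musat and R{\o}rdam proved that the finite-dimensional moment sets need not be closed \cite{MR}. The closest computability result we know is that of Fu, Miller and Slofstra \cite{FMS}, who prove that membership is undecidable for quantum correlation sets of a fixed size. Their reduction sends nonhalting machines into the set, which is compatible with the distance to the set being computable. Ours sends halting machines into the set, and this is what excludes approximation algorithms and families of monotones. The only deep inputs are \cite{JNVWY} for Theorem~\ref{thm:main} and \cite[Theorem~6.1]{Wang} for Theorem~\ref{thm:infinite}.

Section~\ref{sec:moments} fixes notation for unitary moments. Section~\ref{sec:transfer} identifies them with a slice of the reachable set. Sections~\ref{sec:program} and~\ref{sec:quadratic} contain the two encodings, and Section~\ref{sec:proofs} proves both theorems. Section~\ref{sec:outlook} records the limits of the results.

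\section{Unitary moments and elementary reductions}\label{sec:moments}
A \emph{tracial algebra} \((M,\tau)\) is a von Neumann algebra with a faithful normal tracial state. A nonzero corner \(pMp\) carries the trace \(\tau/\tau(p)\). The \emph{Gram matrix} of unitaries \(U_1,\ldots,U_d\in M\) is
\[
 \Gamma_{ij}=\tau(U_iU_j^*).
\]
It is unchanged if every \(U_i\) is replaced by \(U_iU_1^*\), so one may assume \(U_1=1\). It also detects linear relations:
\begin{equation}\label{eq:kernel}
 \sum_i\lambda_iU_i=0\quad\Longleftrightarrow\quad
 \sum_{i,j}\lambda_i\overline{\lambda_j}\,\Gamma_{ij}=0 .
\end{equation}
Let \(\cG_d\) be the set of Gram matrices arising in finite-dimensional tracial algebras. It lies in the compact set \(\cE_d\) of positive semidefinite matrices with unit diagonal. On Hermitian matrices with unit diagonal we use the distance \(\sum_{i<j}|\Gamma_{ij}-\Gamma'_{ij}|\).

Call \((M,\tau)\) \emph{matricial} if it is a tracial ultraproduct of finite-dimensional tracial algebras. Each element of \(\overline{\cG_d}\) is a Gram matrix in a matricial algebra. We use the standard fact that projections, finite partitions of unity into projections, and self-adjoint contractions in an ultraproduct lift to elements of the same kind. In particular, nonzero corners of matricial algebras are matricial.

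\begin{lemma}\label{lem:nets}
Let \(\cX=\cE_d\), or let \(\cX\) be any set with \(\cG_d\subseteq\cX\subseteq\overline{\cG_d}\). If \(0<t<1\) and \(q\ge d^2/t\) is an integer, then every point of \(\overline{\cX}\) is within \(d^2t\) of a point of \(\cX\) with entries in \(q^{-1}\ZZ[\ii]\).
\end{lemma}
\begin{proof}
Weighted direct sums show that \(\cG_d\) is convex. It contains the identity matrix \(I\), the Gram matrix of \(d\) orthonormal unitaries. Replace \(U_j\) in such a family by \(\bar zU_i\), where \(|z|=1\). The only nonzero off-diagonal entries of the new Gram matrix are \(\Gamma_{ij}=z\) and its conjugate. Hence \(\cG_d\), and so also \(\cE_d\), contains the ball of radius one about \(I\).

Let \(\Gamma\in\overline{\cX}\). By convexity of \(\cG_d\) or of \(\cE_d\), the open ball of radius \(t\) about \((1-t)\Gamma+tI\) lies in \(\cX\). There is a grid point within \(d^2/(2q)\le t/2\) of its center, and the center is within \(d^2t/2\) of \(\Gamma\).
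\end{proof}

A sequence \((\varphi_k)\) of real functions on states, or on \(\cE_d\), is \emph{computable} if one algorithm does the following, given \(k\) and a rational \(\varepsilon>0\). It evaluates \(\varphi_k\) within \(\varepsilon\) at any given rational point. It also outputs a rational \(\delta>0\) such that \(\varphi_k\) differs by at most \(\varepsilon\) between any two points at distance at most \(\delta\). This is the usual notion from computable analysis \cite{PER}. By Lemma~\ref{lem:nets}, the minimum of a computable function on \(\cE_d\) can be computed to any precision.

\section{Transferring a tracial gap to thermal operations}\label{sec:transfer}
Throughout this section \((H,\rho)\) is \(d\)-coherent. For \(\Gamma\in\cE_d\), let \(\sigma_\Gamma\) be obtained from \(\rho\) by multiplying \(\rho_{ij}\) by \(\Gamma_{ij}\) for \(i,j\le d\). It is a state by the Schur product theorem, and it has the same diagonal as \(\rho\).

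\begin{theorem}\label{thm:slice}
For \(\Gamma\in\cE_d\),
\[
 \Gamma\in\cG_d\ \Longrightarrow\ \sigma_\Gamma\in\cT(\rho),
 \qquad
 \sigma_\Gamma\in\overline{\cTc(\rho)}\ \Longrightarrow\ \Gamma\in\overline{\cG_d}.
\]
\end{theorem}

\subsection{Realizing a Gram matrix}
Let \(\Gamma\) be the Gram matrix of unitaries \(U_i\in\bigoplus_kM_{n_k}\), where the trace gives weight \(\lambda_k>0\) to the \(k\)-th summand. Let the bath be the space on which this algebra acts, and let \(H_B\) equal the scalar \(-\beta^{-1}\log(\lambda_k/n_k)\) on the \(k\)-th summand. Then \(\Tr(\gamma\,\cdot)\) restricts to the given trace, and every \(U_i\) commutes with \(H_B\). The unitary
\begin{equation}\label{eq:controlled}
 U=\sum_{i\le d}\ket i\bra i\otimes U_i+\sum_{i>d}\ket i\bra i\otimes1
\end{equation}
commutes with \(H+H_B\) and converts \(\rho\) into \(\sigma_\Gamma\). This proves the first implication.

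\subsection{Extracting a Gram matrix}
A catalyst is not in a tracial state. However, if the populations of the system barely change, then the coupling nearly commutes with the state of the catalyst. For an exact statement of this kind, compare \cite{Lie}. We then pass to a trace by Connes' joint distribution trick \cite{Connes}.

Let \(\omega\) be the diagonal part of \(\rho\), let \(\omega_{\min}>0\) be its smallest eigenvalue, and put
\[
 \delta(\sigma)=\Tr\bigl[(\rho-\sigma)(\log\omega+\beta H)\bigr].
\]

\begin{lemma}\label{lem:extract}
Suppose \eqref{eq:conversion} converts \(\rho\) into \(\sigma\), and let \(D=\dim K\cdot\dim B\). Then \(\delta(\sigma)\ge0\). There is \(\Gamma'\in\cG_d\), realized in an algebra of dimension at most \(2^dD^3\), such that
\begin{equation}\label{eq:extract}
 \Bigl|\frac{\sigma_{ij}}{\rho_{ij}}-\Gamma'_{ij}\Bigr|
 \le2\sqrt{\delta(\sigma)/\omega_{\min}}
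 \qquad(i\ne j,\ i,j\le d).
\end{equation}
\end{lemma}
\begin{proof}
Put \(\eta=\kappa\otimes\gamma\) and \(H'=H_K+H_B\), so that \([\eta,H']=0\). In this proof \(\|\cdot\|_2\) is the unnormalized Hilbert--Schmidt norm.

\smallskip\noindent\emph{The coherences.}
The blocks \(U_{ik}=\bra iU\ket k\) satisfy \([H',U_{ik}]=(h_k-h_i)U_{ik}\). In the sum
\[
 \sigma_{ij}=\sum_{k,l}\rho_{kl}\Tr(U_{ik}\,\eta\,U_{jl}^*),
\]
a term can therefore be nonzero only if \(h_k-h_l=h_i-h_j\). Let \(i\ne j\) and \(i,j\le d\). Then \(h_i\ne h_j\), and \(d\)-coherence leaves only \((k,l)=(i,j)\). With the contractions \(V_i=U_{ii}\), we obtain
\begin{equation}\label{eq:coherence}
 \sigma_{ij}=\rho_{ij}\Tr(V_i\,\eta\,V_j^*).
\end{equation}

\smallskip\noindent\emph{Approximate commutation.}
The time average of \(\rho\) is \(\omega\). Hence the average of \(\Omega\) under the total time evolution is \(\bar\Omega=U(\omega\otimes\eta)U^*\). Its marginal on \(K\) is still \(\kappa\), so its support lies in that of \(\omega\otimes\eta\). It has the same entropy as \(\omega\otimes\eta\). Since \(\log\omega\) and \(H_B\) commute with the total Hamiltonian, their expectations in \(\Omega\) and \(\bar\Omega\) agree. The relative entropy is therefore
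\[
 D(\bar\Omega\,\|\,\omega\otimes\eta)
 =\Tr[(\rho-\sigma)\log\omega]
  +\beta\bigl(\Tr\Omega H_B-\Tr\gamma H_B\bigr).
\]
The total energy is conserved and the energy of the catalyst is unchanged. Thus the last bracket equals \(\Tr[(\rho-\sigma)H]\), and the relative entropy is \(\delta(\sigma)\).

For any two states,
\(\|\sqrt X-\sqrt Y\|_2^2\le-2\log\Tr\sqrt X\sqrt Y\le D(X\|Y)\).
It follows that \(\|[U,\sqrt\omega\otimes\sqrt\eta]\|_2^2\le\delta(\sigma)\). Taking the \((i,i)\) block gives
\begin{equation}\label{eq:commutator}
 \|[V_i,\sqrt\eta]\|_2\le\sqrt{\delta(\sigma)/\omega_{\min}} .
\end{equation}

\smallskip\noindent\emph{Passage to a trace.}
Let \(\pi_\lambda=1_{(\lambda,\infty)}(\eta)\), so that \(\eta=\int_0^\infty\pi_\lambda\,d\lambda\). Write \(\eta_a\) for the eigenvalues of \(\eta\). For a contraction \(V\), computing in an eigenbasis and applying Cauchy--Schwarz gives
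\begin{equation}\label{eq:connes}
\begin{aligned}
 \int_0^\infty\|(1-\pi_\lambda)V\pi_\lambda\|_2^2\,d\lambda
 &=\sum_{a,b}|V_{ab}|^2(\eta_b-\eta_a)_+\\
 &\le\|[V,\sqrt\eta]\|_2\,\|V\sqrt\eta+\sqrt\eta\,V\|_2
 \le2\|[V,\sqrt\eta]\|_2 .
\end{aligned}
\end{equation}
There are at most \(D\) distinct nonzero projections \(\pi_\lambda\). Let \(M\) be the direct sum of the full matrix algebras on their ranges, with the tracial state \(\tau=\int_0^\infty\Tr\,d\lambda\). Let \(\widetilde V_i\in M\) have components \(\pi_\lambda V_i\pi_\lambda\). Then
\[
 \Tr(V_i\,\eta\,V_j^*)-\tau(\widetilde V_i\widetilde V_j^*)
 =\int_0^\infty\Tr\bigl(\pi_\lambda V_j^*(1-\pi_\lambda)V_i\pi_\lambda\bigr)\,d\lambda .
\]
By Cauchy--Schwarz, \eqref{eq:connes} and \eqref{eq:commutator}, this has modulus at most \(2\sqrt{\delta(\sigma)/\omega_{\min}}\).

Finally, polar decomposition writes each contraction \(\widetilde V_i\) as the mean of two unitaries \(W_i^+,W_i^-\in M\). Take \(2^d\) equally weighted copies of \(M\), indexed by sign vectors \(s\), and form the unitaries \(\bigoplus_sW_i^{s_i}\). Their Gram matrix \(\Gamma'\) has off-diagonal entries \(\tau(\widetilde V_i\widetilde V_j^*)\). Together with \eqref{eq:coherence}, this proves \eqref{eq:extract}.
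\end{proof}

If states \(\sigma^{(k)}\in\cTc(\rho)\) converge to \(\sigma_\Gamma\), then \(\delta(\sigma^{(k)})\to\delta(\sigma_\Gamma)=0\). The matrices supplied by Lemma~\ref{lem:extract} then converge to \(\Gamma\). This proves the second implication of Theorem~\ref{thm:slice}.

\section{A programmable system in twelve operators}\label{sec:program}
A \emph{label system} consists of a partition of \(\{0,\ldots,n-1\}\) into \(\nu\) blocks, together with a nonempty set \(\cL\) of ordered pairs of labels. We require that \(\cL\) contain every pair of distinct labels from a common block. A \emph{solution} in a tracial algebra is a family of projections \(p_i\) with
\begin{equation}\label{eq:source}
 \sum_{i\in\Lambda}p_i=1\quad\text{for each block }\Lambda,
 \qquad p_ip_j=0\quad\text{for }(i,j)\in\cL .
\end{equation}
The relations \eqref{eq:R1}--\eqref{eq:R6} below depend on a label system only through finitely many rational coefficients.

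\begin{theorem}\label{thm:program}
If a label system has a solution in \((M,\tau)\), then its relations \eqref{eq:R1}--\eqref{eq:R6} have a solution in a matrix algebra over \(M\). If these relations have a solution in \((M,\tau)\), then the label system has a solution in a nonzero corner of \(M\).
\end{theorem}

\subsection{The finite source}
We use \(\mathrm{MIP}^*=\mathrm{RE}\) in the following form \cite[Section~12]{JNVWY}. From a Turing machine one can compute a finite two-player game with two properties. If the machine does not halt, no finite-dimensional strategy wins with probability greater than \(1/2\). If it halts, there is a perfect finite-dimensional strategy that is projective and consistent. Consistency means that the players have the same local space, and that the shared vector satisfies \((P\otimes1)\psi=(1\otimes P)\psi\) for each measurement projection \(P\) of either player.

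\begin{lemma}\label{lem:source}
From a Turing machine one can compute a label system with the following properties. If the machine halts, the system has a finite-dimensional solution. Otherwise it has no solution in any matricial algebra.
\end{lemma}
\begin{proof}
The labels are the triples (player, question, answer), with one block for each player and question. Put in \(\cL\) the pairs of distinct labels from a common block, and the pairs that lose on a question pair of positive probability. Adding an unused question with two answers ensures \(\cL\ne\varnothing\).

For a consistent strategy, \(\tau(X)=\langle\psi,(X\otimes1)\psi\rangle\) is a trace on the algebra generated by the measurement projections. Indeed \(\tau(XP)=\langle\psi,(X\otimes P)\psi\rangle=\tau(PX)\) for each generator \(P\). The probability of the answer pair \((i,j)\) is \(\tau(p_ip_j)\). If the strategy is perfect, dividing by the null ideal of \(\tau\) gives a solution of \eqref{eq:source}.

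Conversely, lift a solution in a matricial algebra to projective measurements in finite-dimensional tracial algebras. Along the ultrafilter, \(\tau(p_ip_j)\to0\) for all \((i,j)\in\cL\). Each of these traces is a convex combination of normalized matrix traces. A matrix trace is realized by a maximally entangled vector, with the second player using transposes. Hence the game has finite-dimensional strategies whose winning probabilities tend to one, and the machine halts.
\end{proof}

\subsection{The relations}
Put \(m=n+1\) and \(N=nm\). Since \(n\) and \(m\) are coprime, the points \((k,k)\) run through the whole grid \(\ZZ_n\times\ZZ_m\) with period \(N\). Define two nonempty proper subsets of the grid, and encode them as binary expansions:
\begin{equation}\label{eq:theta}
 \Pi_1=\cL,\qquad \Pi_2=\{(i,i):0\le i<n\},\qquad
 \theta_s=\sum_{k\ge0}2^{-k-1}\,1_{\Pi_s}(k,k).
\end{equation}
The numbers \(\theta_1,\theta_2\) are rational and computable from the label system.

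The unknowns are two unitaries \(a,b\), three operators \(0\le x,y_1,y_2\le1\), and seven projections \(e,r_1,r_2,g_1,g_2,q_1,q_2\). For \(s=1,2\), we impose
\begin{gather}
 ab=ba,\qquad q_1b=bq_1,\qquad q_2a=aq_2,\label{eq:R1}\\
 xr_s=r_sx,\qquad xg_s=g_sx,\qquad xq_s=q_sx,\label{eq:R2}\\
 a^*xa=x+\tfrac1n-r_1,\qquad b^*xb=x+\tfrac1m-r_2,\label{eq:R3}\\
 (ab)^*y_s(ab)=2y_s-g_s,\label{eq:R4}\\
 xe=\tfrac1{2N}e,\qquad y_se=\theta_se,\qquad \tau(e)=\tfrac1N,\label{eq:R5}\\
 q_1q_2g_1=0,\qquad (q_1-q_2)g_2=0,\qquad \tau(q_1)=\tfrac\nu n.\label{eq:R6}
\end{gather}
The operator \(x\) records a position on the grid, and \(a,b\) move this position. The doubling relation \eqref{eq:R4} prints the digits of \(\theta_s\) along the grid.

\subsection{The exact witness}
Let \((p_i)\) solve \eqref{eq:source} in \(M\), and set \(p_n=0\). Work in \(M_N(M)\), with matrix indices \((i,j)\in\ZZ_n\times\ZZ_m\). Let \(a\) and \(b\) be the cyclic shifts that add one to \(i\) and to \(j\). The other unknowns are diagonal, with the following entries at \((i,j)\), where braces denote fractional parts:
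\begin{gather*}
 x=\Bigl\{\frac1{2N}+\frac in+\frac jm\Bigr\},\qquad
 r_1=\Bigl\lfloor x+\frac1n\Bigr\rfloor,\qquad
 r_2=\Bigl\lfloor x+\frac1m\Bigr\rfloor,\qquad e=1_{\{(0,0)\}}(i,j),\\
 g_s=1_{\Pi_s}(i,j),\qquad
 y_s=\sum_{k\ge0}2^{-k-1}1_{\Pi_s}(i+k,j+k),\qquad
 q_1=p_i,\qquad q_2=p_j .
\end{gather*}
Relations \eqref{eq:R1}--\eqref{eq:R5} follow by substitution. The first two equations of \eqref{eq:R6} hold by the definitions of \(\Pi_1\) and \(\Pi_2\). The last holds because \(\sum_{i<n}\tau(p_i)=\nu\). This proves the first half of Theorem~\ref{thm:program}.

\subsection{Decoding an arbitrary solution}
One observation controls both the position and the digits.

\begin{lemma}\label{lem:carry}
Let \(0\le y\le1\), let \(u\) be unitary, and let \(g\) be a projection with \(u^*yu=\alpha y+\mu-g\), where \(\alpha,\mu\) are real. Let \(f\) be a projection that commutes with \(g\) and satisfies \(yf=\lambda f\). If \(\lambda'=\alpha\lambda+\mu\) lies in \((0,2)\setminus\{1\}\), then
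\[
 gf=\lfloor\lambda'\rfloor f,\qquad y\,(ufu^*)=\{\lambda'\}\,ufu^* .
\]
\end{lemma}
\begin{proof}
The operator \(u^*yu\) acts as the scalar \(\lambda'-1\) on the range of \(gf\), and as \(\lambda'\) on the range of \((1-g)f\). Exactly one of these numbers lies in \([0,1]\), so the projection belonging to the other is zero. Thus \(gf=\lfloor\lambda'\rfloor f\) and \(u^*yu\,f=\{\lambda'\}f\). Conjugate by \(u\).
\end{proof}

Now let \eqref{eq:R1}--\eqref{eq:R6} hold in \((M,\tau)\).

\smallskip\noindent\emph{The grid.}
For \((i,j)\in\ZZ_n\times\ZZ_m\), let \(e_{ij}\) be the eigenprojection of \(x\) for the value \(\{\frac1{2N}+\frac in+\frac jm\}\). These values are distinct odd multiples of \(\frac1{2N}\), and adding \(\frac1n\) or \(\frac1m\) to one of them never gives an integer. By \eqref{eq:R2}, every \(e_{ij}\) commutes with \(r_s,g_s,q_s\). Lemma~\ref{lem:carry} and \eqref{eq:R3} give
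\[
 ae_{ij}a^*\le e_{i+1,j},\qquad be_{ij}b^*\le e_{i,j+1}.
\]
By \eqref{eq:R5}, \(e\le e_{00}\). So each of the \(N\) orthogonal projections \(e_{ij}\) dominates a conjugate of \(e\), which has trace \(1/N\). Since \(\tau\) is faithful,
\begin{equation}\label{eq:grid}
 e_{ij}=a^ib^j\,e\,b^{-j}a^{-i}\quad(i,j\ge0),\qquad \sum_{(i,j)\in\ZZ_n\times\ZZ_m}e_{ij}=1 .
\end{equation}

\smallskip\noindent\emph{The digits.}
Put \(\theta_{s,k}=\sum_{l\ge0}2^{-l-1}1_{\Pi_s}(k+l,k+l)\). The digit sequence is periodic and not constant, so \(0<\theta_{s,k}<1\). Hence
\[
 2\theta_{s,k}=1_{\Pi_s}(k,k)+\theta_{s,k+1}\in(0,2)\setminus\{1\}.
\]
Start from \(y_se_{00}=\theta_{s,0}e_{00}\) and apply Lemma~\ref{lem:carry} repeatedly to \eqref{eq:R4}. By induction, \(y_se_{kk}=\theta_{s,k}e_{kk}\) and \(g_se_{kk}=1_{\Pi_s}(k,k)e_{kk}\) for all \(k\ge0\). The points \((k,k)\) cover the grid, so
\begin{equation}\label{eq:digits}
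 g_s=\sum_{(i,j)\in\Pi_s}e_{ij}.
\end{equation}

\smallskip\noindent\emph{The source projections.}
For \(0\le i<n\) and \(0\le j<m\), define
\[
 p_i=e\,a^{-i}q_1a^i\,e,\qquad p_j'=e\,b^{-j}q_2b^j\,e,\qquad W_{ij}=a^ib^je .
\]
The partial isometry \(W_{ij}\) identifies \(eMe\) with \(e_{ij}Me_{ij}\). By \eqref{eq:R1},
\[
 W_{ij}^*q_1W_{ij}=p_i,\qquad W_{ij}^*q_2W_{ij}=p_j' .
\]
Since \(q_1,q_2\) commute with \(e_{ij}\), the operators \(p_i,p_j'\) are projections. Compress the first two equations of \eqref{eq:R6} by \(W_{ij}\) and use \eqref{eq:digits}. This gives \(p_i=p_i'\) for \(i<n\), and \(p_ip_j=0\) for \((i,j)\in\cL\).

Let \(\tau_e=N\tau\) be the trace of \(eMe\). From \eqref{eq:grid} and \eqref{eq:R6},
\[
 \frac\nu n=\tau(q_1)=m\sum_{i<n}\tau(p_i)=\frac1n\sum_{i<n}\tau_e(p_i).
\]
The projections in a block are orthogonal, so each of the \(\nu\) blocks contributes at most one to the last sum. Every block therefore sums to \(e\). Thus \((p_i)\) solves \eqref{eq:source} in \(eMe\), and Theorem~\ref{thm:program} is proved.

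\section{Quadratic encoding in 491 unitaries}\label{sec:quadratic}
By a \emph{penalty} we mean a function of \(\Gamma\) that is a finite sum of absolute values of affine forms with coefficients in \(\QQ(\ii)\).

\begin{theorem}\label{thm:gram}
From a Turing machine one can compute a penalty \(f\) on \(\cE_{491}\) with the following properties. If the machine halts, \(f\) vanishes at a point of \(\cG_{491}\). Otherwise \(f\) has no zero on \(\overline{\cG_{491}}\).
\end{theorem}

\subsection{Projection geometry}
Consider \(\ell\) unitary letters and a list of \(p\) ordered pairs of letters. A \emph{monomial} is \(1\), a letter, or the product of a listed pair. A \emph{quadratic system} is a finite set of equations of the forms
\begin{equation}\label{eq:quadsystem}
 \sum_wc_ww=0,\qquad \sum_wc_w\operatorname{Re}\tau(w)=c,
\end{equation}
where \(w\) runs over the monomials and all coefficients are rational.

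\begin{proposition}\label{prop:linearize}
Let \(d=16+11\ell+4p\). From a quadratic system one can compute a penalty \(f\) on \(\cE_d\) with the following properties. A solution in \((M,\tau)\) gives \(d\) unitaries in \(M_3(M)\) whose Gram matrix is a zero of \(f\). Conversely, \(d\) unitaries in \((M,\tau)\) whose Gram matrix is a zero of \(f\) give a solution in a nonzero corner of \(M\).
\end{proposition}
\begin{proof}
We introduce operators \(E_1,E_2,E_3\) with \(E_1+E_2+E_3=1\), together with a family of \emph{edges}. Each edge is an operator with a type \(ab\in\{12,23,13\}\). There are edges \(T_{ab}[w]\) of all three types when \(w\) is \(1\) or a letter, and one edge \(T_{13}[vv']\) for each listed pair. The \emph{triangles} are the triples
\begin{equation}\label{eq:triangles}
\begin{gathered}
 (T_{12}[1],T_{23}[1],T_{13}[1]),\qquad
 (T_{12}[v],T_{23}[v'],T_{13}[vv']),\\
 (T_{12}[v],T_{23}[1],T_{13}[v]),\qquad
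 (T_{12}[1],T_{23}[v],T_{13}[v]),
\end{gathered}
\end{equation}
for all listed pairs \((v,v')\) and all letters \(v\). There are \(3+3\ell+p\) edges and \(1+2\ell+p\) triangles.

For an operator \(S\), put \(S^\sharp=(3+4\ii S)/5\). If \(S\) is unitary, then \((S^\sharp)^*S^\sharp=1+\frac{12\ii}{25}(S-S^*)\). So \(S^\sharp\) is unitary exactly when \(S=S^*\). We require the following expressions to be unitary:
\begin{enumerate}[(1)]
 \item \(1\), the three operators \(1-2E_a\), and \((1-2E_a)^\sharp\) for \(a=1,2\);
 \item for each edge \(T\) of type \(ab\), with \(c\) the remaining index,
 \[
  T+E_c,\qquad (T+E_c)^\sharp,\qquad \tfrac15(3T+4E_a-4E_b)+E_c;
 \]
 \item for each triangle \((T,T',T'')\), the operator \(\frac13\bigl(2(T+T'+T'')-1\bigr)\).
\end{enumerate}
Their number is \(6+3(3+3\ell+p)+(1+2\ell+p)=d\). We also impose, for the two kinds of equations in \eqref{eq:quadsystem},
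\begin{equation}\label{eq:imposed}
 \sum_wc_wT_{13}[w]=0,\qquad
 \tfrac32\sum_wc_w\,\tau\bigl(T_{13}[w]\,T_{13}[1]^*\bigr)=c .
\end{equation}

Name the \(d\) expressions \(U_1=1,U_2,\ldots,U_d\). Each \(E_a\) and each edge is a linear combination of the \(U_i\). A family of unitaries with \(U_1=1\) therefore has the listed form exactly when it satisfies finitely many explicit linear relations. By \eqref{eq:kernel}, these relations and the conditions \eqref{eq:imposed} are affine equations on the Gram matrix. Let \(f\) be the sum of the absolute values of their defects.

Suppose that unitaries in \((M,\tau)\) have \(f(\Gamma)=0\), and normalize \(U_1=1\). By (1), the \(E_a\) are projections with sum \(1\), so they are orthogonal. By the first two entries of (2), each edge \(T\) is self-adjoint. Put \(Z=E_a-E_b\), and write \([X,Y]_+=XY+YX\). Squaring the first and third entries of (2) gives
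\[
 T^2+[T,E_c]_+=1-E_c,\qquad
 9T^2+12[T,Z]_++15[T,E_c]_+=9(1-E_c).
\]
Eliminating \(T^2\) shows that \(T\) anticommutes with \(2E_a-2E_b+E_c\). Among the eigenvalues \(2,-2,1\), only the pair \(2,-2\) has sum zero. Hence \(T=t+t^*\), where \(t=E_aTE_b\). The first equation now gives \(tt^*=E_a\) and \(t^*t=E_b\).

Condition (3) says that \(P=\frac13(1+T+T'+T'')\) is a projection. Let \(t,t',t''\) be the partial isometries of the three edges. The \((1,3)\) block of \(P^2=P\) reads \(2t''+tt'=3t''\), so
\begin{equation}\label{eq:product}
 t''=tt' .
\end{equation}
The first triangle in \eqref{eq:triangles} thus supplies matrix units, which identify \(M\) with \(M_3(E_1ME_1)\). Each edge of type \(ab\) has a unitary of \(E_1ME_1\) in block \((a,b)\) and its adjoint in block \((b,a)\). By \eqref{eq:product}, the three edges of a letter carry the same unitary, and \(T_{13}[vv']\) carries the product of the unitaries of \(v\) and \(v'\). The \(c_w\) are real, so \eqref{eq:imposed} is precisely \eqref{eq:quadsystem} in \(E_1ME_1\).

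Conversely, given a solution in \(M\), let the \(E_a\) be the diagonal matrix units of \(M_3(M)\). Let \(T_{ab}[w]\) have \(w\) in block \((a,b)\) and \(w^*\) in block \((b,a)\). Each edge anticommutes with \(Z\), annihilates \(E_c\), and has square \(1-E_c\). This gives (1) and (2). For a triangle carrying \(v,v',vv'\), the operator \(P\) equals \(\frac13\xi^*\xi\) with \(\xi=(1,v,vv')\), and so is a projection. This gives (3). Finally, \eqref{eq:imposed} follows from \eqref{eq:quadsystem}.
\end{proof}

\subsection{The word count}
We rewrite \eqref{eq:R1}--\eqref{eq:R6} as a quadratic system. Write each of the seven projections as \((1+s)/2\), where \(s\) is a unitary letter with \(s^2=1\). Write each of \(x,y_1,y_2\) as \((2+z+\bar z)/4\), where \(z,\bar z\) are unitary letters with \(z\bar z=1\). Every operator \(0\le y\le1\) has this form, with \(z=2y-1+2\ii\sqrt{y-y^2}\). Keep \(a,b\), and add letters \(c=ab\) and \(u=s_{q_1}s_{q_2}\). There are \(\ell=7+6+2+2=17\) letters.

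Multiply the equations in \eqref{eq:R3} and \eqref{eq:R4} on the left by \(a\), \(b\) and \(c\), respectively. Write \(q_1q_2g_1=0\) as \((1+s_{q_1}+s_{q_2}+u)(1+s_{g_1})=0\). All equations now have the form \eqref{eq:quadsystem}. Table~\ref{tab:count} lists the products that occur.

\begin{table}[ht]
\centering
\caption{Two-letter words in the quadratic system.}\label{tab:count}
\small
\begin{tabular}{@{}llr@{}}
\toprule
Origin & Words & Count\\
\midrule
Types of the unknowns & \(s^2\), \(z\bar z\) & 10\\
\eqref{eq:R1} & \(ab\), \(ba\), \(s_{q_1}b\), \(bs_{q_1}\), \(s_{q_2}a\), \(as_{q_2}\) & 6\\
\eqref{eq:R2} & \(zs\), \(\bar zs\), \(sz\), \(s\bar z\), for six projections & 24\\
\eqref{eq:R3}, \eqref{eq:R4} & \(zv\), \(\bar zv\), \(vz\), \(v\bar z\), \(vs\), for four equations & 20\\
\eqref{eq:R5} & \(zs_e\), \(\bar zs_e\), for \(x,y_1,y_2\) & 6\\
\eqref{eq:R6} & \(s_{q_1}s_{q_2}\), \(s_{q_1}s_{g_1}\), \(s_{q_2}s_{g_1}\), \(us_{g_1}\), \(s_{q_1}s_{g_2}\), \(s_{q_2}s_{g_2}\) & 6\\
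\midrule
Total & & 72\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:gram}]
Compute the label system of Lemma~\ref{lem:source}, and apply Proposition~\ref{prop:linearize} to its relations. The number of unitaries is \(16+11\cdot17+4\cdot72=491\), whatever the machine.

If the machine halts, Theorem~\ref{thm:program} and Proposition~\ref{prop:linearize} turn a finite-dimensional solution into a zero of \(f\) in \(\cG_{491}\). Conversely, a zero in \(\overline{\cG_{491}}\) is a Gram matrix in a matricial algebra. The same two results give a solution of the label system in a corner of a corner, which is again matricial. By Lemma~\ref{lem:source}, the machine halts.
\end{proof}

\section{Uncomputability and infinite baths}\label{sec:proofs}
\subsection{The reachable set}
\begin{proposition}\label{prop:nocut}
Let \(d\ge491\). No computable sequence \((\varphi_k)\) on \(\cE_d\) satisfies
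\[
 \overline{\cG_d}=\{\Gamma\in\cE_d:\varphi_k(\Gamma)\le0\text{ for all }k\}.
\]
In particular, the distance to \(\overline{\cG_d}\) is not a computable function on \(\cE_d\).
\end{proposition}
\begin{proof}
Theorem~\ref{thm:gram} holds for every \(d\ge491\): let \(f\) ignore the additional indices, and pad a witness with identity operators. Suppose such a sequence exists. Given a machine and its penalty \(f\), we can compute to any precision the numbers
\[
 \mu_k=\min_{\Gamma\in\cE_d}\max\{f(\Gamma),\varphi_1(\Gamma),\ldots,\varphi_k(\Gamma)\}.
\]
By compactness, some \(\mu_k\) is positive exactly when \(f\) has no zero on \(\overline{\cG_d}\), that is, exactly when the machine does not halt. Searching for a positive \(\mu_k\) while running the machine would decide the halting problem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(\cX=\{\Gamma\in\cE_d:\sigma_\Gamma\in\cS\}\). Theorem~\ref{thm:slice} gives
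\[
 \cG_d\subseteq\cX\subseteq\overline{\cG_d},\qquad
 \{\Gamma\in\cE_d:\sigma_\Gamma\in\overline{\cS}\}=\overline{\cG_d}.
\]
The map \(\Gamma\mapsto\sigma_\Gamma\) is affine with coefficients in \(\QQ(\ii)\). Composing it with a sequence as in (c) would contradict Proposition~\ref{prop:nocut}. This proves (c). The distance to \(\cS\) is \(1\)-Lipschitz and has zero set \(\overline{\cS}\), so (b) follows from (c).

An algorithm as in (a) would decide which rational matrices lie in \(\cX\). By Lemma~\ref{lem:nets}, it would produce arbitrarily fine finite nets of \(\overline{\cG_d}\), with known accuracy. The distance to \(\overline{\cG_d}\) would then be computable, contrary to Proposition~\ref{prop:nocut}.

Suppose that \(b\) is as in (d). Let \(\Gamma\in\cG_d\) and \(0<\varepsilon<1\). Some conversion with \(D\le b(\varepsilon)\) has an output \(\sigma\) within \(\varepsilon\) of \(\sigma_\Gamma\). Then \(\delta(\sigma)\le\varepsilon\|\log\omega+\beta H\|\). By Lemma~\ref{lem:extract}, \(\Gamma\) is within \(C\sqrt\varepsilon\) of a Gram matrix from an algebra of dimension at most \(2^db(\varepsilon)^3\). Here \(C\) is an integer that depends only on \(H,\rho,\beta\). The Gram matrices from algebras of bounded dimension can be approximated to any precision by searching over block sizes, trace weights and nets of the unitary groups. Again the distance to \(\overline{\cG_d}\) would be computable.
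\end{proof}

\subsection{A state that needs an infinite bath}
Theorem~6.1 of \cite{Wang} provides a Hermitian polynomial \(\Psi\) of degree two in 214 self-adjoint variables with two properties. Its normalized trace is at least \(3/4\) on every tuple of self-adjoint matrix contractions. Its trace is \(-1\) at a specified tuple of self-adjoint unitaries \(X_1,\ldots,X_{214}\) in a tracial algebra \((M,\tau)\).

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let \(\Gamma\) be the Gram matrix of the 429 unitaries \(1\), \(X_k\), \(X_k^\sharp\), padded with identity operators if \(d>429\). With the trivial time evolution, \(\tau\) is a KMS state at every \(\beta\), so \((M,\tau)\) is an infinite bath. The coupling \eqref{eq:controlled} is invariant under the joint evolution and converts \(\rho\) into \(\sigma_\Gamma\).

Suppose \(\sigma_\Gamma\in\overline{\cTc(\rho)}\). By Theorem~\ref{thm:slice}, \(\Gamma\) is the Gram matrix of unitaries in a matricial algebra. We may take the first of them to be \(1\). By \eqref{eq:kernel}, the next 428 have the form \(Y_k\), \(Y_k^\sharp\), and hence each \(Y_k\) is self-adjoint. The tuples \(Y\) and \(X\) have the same moments of degree at most two, so \(\Psi(Y)\) has trace \(-1\). But \(Y\) lifts to self-adjoint contractions in finite-dimensional tracial algebras, where the trace of \(\Psi\) is at least \(3/4\). This is a contradiction.
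\end{proof}

\section{Consequences, comparisons, and remaining questions}\label{sec:outlook}
The condition on Bohr frequencies is not a real restriction on large systems. Given \(k\) energies with distinct differences, at most \(k^3+k^2\) values fail to extend the list. So any Hamiltonian with at least \(491^3\) distinct eigenvalues has 491 levels that satisfy condition (i). An equal mixture of their uniform superposition with the maximally mixed state satisfies (ii). Theorem~\ref{thm:main} therefore applies to every sufficiently long harmonic ladder and to every sufficiently large collection of identical noninteracting spins.

The hard instances involve no change of populations; only coherences are damped. For every \(\Gamma\in\cE_d\), the state \(\sigma_\Gamma\) is reached from \(\rho\) by a time-covariant Gibbs-preserving channel, namely a Schur multiplier. On these instances the conditions of \cite{GJBDM} thus reduce to positivity of \(\Gamma\). All of the uncomputability comes from the requirement that the channel be implemented with a thermal bath. By Theorem~\ref{thm:main}(c), no computable list of additional inequalities can express that requirement.

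Our results do not cover catalysts that carry coherence, since the proof of Lemma~\ref{lem:extract} uses \([\kappa,H_K]=0\). Such catalysts can change the problem substantially; see Shiraishi and Takagi \cite{ST} for a free-energy criterion when they may also become correlated with the system. We have made no attempt to optimize the numbers 491 and 429.

We leave three questions open.
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=2pt]
 \item What is the least number of levels for which the reachable set can be uncomputable? Is it always computable for a qutrit?
 \item Does Theorem~\ref{thm:main} persist for coherent catalysts that must be returned exactly and uncorrelated?
 \item What is the least number of levels on which an infinite bath reaches a state that finite baths cannot approximate?
\end{enumerate}

\end{document}
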